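\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate,cite,hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[Weighted restriction and circular means]{Furstenberg sets, weighted restriction, and Wolff's problem on circular means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we use the Furstenberg set theorem to prove sharp $L^q$ estimates for the planar Fourier extension operator with respect to fractal measures. They apply to a problem of Wolff from 1999, which asks for the decay of the $L^p$ circular means, $1\leq p<2$, of the Fourier transform of a measure of finite $\alpha$-energy. For $\alpha=1$ we solve it completely: the exponent is $\min\{\frac1{2p},\frac13\}$. For $\frac12<\alpha<2$ we solve it when $p\geq\max\{\frac32,\frac3{1+\alpha}\}$. If the circle is replaced by the parabola, we find the exponent for all these $\alpha$ and all $1\leq p\leq 2$.
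\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a finite Borel measure on the unit disc with finite energy
$$I_\alpha(\mu):=\iint|x-y|^{-\alpha}\,d\mu(x)\,d\mu(y),$$
and let $\pi_e\mu$ be its orthogonal projection in the direction $e\in S^1$, so that $\widehat{\pi_e\mu}(R)=\hat\mu(Re)$. Kaufman's proof \cite{Kau68} of the Marstrand projection theorem rests on the fact that this quantity is $O(R^{-\alpha/2})$ in the mean square, when one averages over both $e$ and $R$. Estimates of projections beyond $L^2$ carry more geometric information. Dabrowski, Orponen and Villa \cite{DOV22} applied them to Furstenberg sets, and Li and Liu \cite{LL24} to dual Furstenberg sets. In this paper the information flows the other way. We use Furstenberg sets to study $\widehat{\pi_e\mu}(R)$ at a single frequency $R$.

For a compact $C^2$ curve $\Gamma$ with nonvanishing curvature, denote by $\sigma_p(\alpha;\Gamma)$ the supremum of all $\sigma$ such that
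\begin{equation}\label{def-sigma}
\|\hat\mu(R\,\cdot)\|_{L^p(\Gamma)}\lesssim R^{-\sigma}I_\alpha(\mu)^{1/2}
\end{equation}
uniformly in $\mu$ and $R\geq1$, and write $\sigma_p(\alpha):=\sigma_p(\alpha;S^1)$. By the work of Mattila \cite{Mat87} and Wolff \cite{Wol99}, $\sigma_2(\alpha)$ equals $\frac\alpha2$, $\frac14$, $\frac\alpha4$ on $(0,\frac12]$, $[\frac12,1]$, $[1,2)$ respectively. Wolff asked what happens for $1\leq p<2$, where the open range is $\frac12<\alpha<2$, and he showed that this question is tied to the Furstenberg set problem.

The Furstenberg set problem in the plane was solved by Ren and Wang \cite{RW23}, building on Orponen and Shmerkin \cite{OS23}. After that Wu \cite{Wu25} proved $\sigma_p(1)=\frac1{2p}$ for $\frac95\leq p\leq2$. Further estimates and examples are due to Cao, Guo and Li \cite{CGL26}. We also refer to their paper for a result of Wang, who obtained the value $\frac1{2p}$ for $\frac{9-\sqrt{33}}4\leq\alpha<1$ in a range of $p$. To our knowledge $\sigma_1(\alpha)$ was not known for any $\alpha\in(\frac12,2)$.

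\subsection{Weighted restriction estimates}
Suppose $\phi\in C^2([0,1])$ and $\phi''$ does not vanish. The extension operator is
$$Eg(z):=\int_0^1e^{2\pi i(z_1\xi+z_2\phi(\xi))}g(\xi)\,d\xi,\quad z\in\R^2.$$
In the whole paper
$$\beta:=\min\{\alpha,1\}.$$

\begin{thm}\label{thm-restriction}
Suppose $\frac12\leq\alpha\leq2$, $2\leq q\leq\infty$, and $\nu$ is a Borel measure on $\R^2$ with
\begin{equation}\label{ball}
\nu(B(z,r))\leq r^\alpha,\quad\forall\,z\in\R^2,\ \forall\,r\geq1.
\end{equation}
Then for all $\epsilon>0$ and $R\geq1$,
$$\|Eg\|_{L^q(B(0,R),\,\nu)}\lesssim_{\epsilon}R^{\kappa+\epsilon}\|g\|_{L^q},$$
where
$$\kappa:=\max\left\{0,\ \frac{\alpha+\beta+1}{2q}-\frac12,\ \frac\alpha q-\frac{1+\alpha}6\right\}.$$
For $\phi(\xi)=\xi^2$ the exponent $\kappa$ is sharp for all $\alpha$ and $q$.
\end{thm}

Up to $R^\epsilon$, the case $\alpha=2$ is the restriction theorem in the plane \cite{Zyg74}, and the case $q=2$ is Wolff's theorem. The first two terms in $\kappa$ are necessary for every curve. In particular, for $\alpha=1$ we obtain
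$$\|Eg\|_{L^3(B(0,R),\,\nu)}\lesssim_\epsilon R^\epsilon\|g\|_{L^3},$$
and there is no curve for which $3$ can be lowered.

\subsection{$L^p$ circular means}
Denote
$$K_p(\alpha):=\begin{cases}\frac1{2p},&\frac12\leq\alpha\leq1,\\[2pt]\frac{\alpha-1}2+\frac{2-\alpha}{2p},&1\leq\alpha<2.\end{cases}$$

\begin{thm}\label{thm-means}
Suppose $\frac12\leq\alpha<2$ and $1\leq p\leq2$. Then for every $\Gamma$ as above,
\begin{equation}\label{two-sided}
\min\left\{K_p(\alpha),\frac{1+\alpha}6\right\}\leq\sigma_p(\alpha;\Gamma)\leq\min\left\{K_p(\alpha),\frac\alpha{\alpha+\beta+1}\right\}.
\end{equation}
If $\Gamma$ is an arc of a parabola, the first inequality is an equality. For the circle, \eqref{two-sided} gives
\begin{enumerate}[(1)]
\item $\sigma_p(1)=\min\{\frac1{2p},\frac13\}$ for all $1\leq p\leq2$;
\item $\sigma_p(\alpha)=K_p(\alpha)$ for all $\frac3{1+\beta}\leq p\leq2$.
\end{enumerate}
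\end{thm}

So the formula $\sigma_p(1)=\frac1{2p}$ in \cite{Wu25} persists exactly down to $p=\frac32$. In terms of projections, the case $p=1$ says that for each $R$ one has $|\widehat{\pi_e\mu}(R)|\leq R^{-\frac{1+\alpha}6+\epsilon}$ outside a set of directions of measure $O(R^{-\epsilon/2})$.

We do not determine $\sigma_p(\alpha)$ for the circle when $\alpha\neq\frac12,1$ and $p<\frac3{1+\beta}$, although the two sides of \eqref{two-sided} never differ by more than $0.012$. Since the lower bound is attained by the parabola, any improvement of it must use more about the circle than its curvature.

\subsection{The role of Furstenberg sets}
An $(s,1)$-Furstenberg set has dimension at least $\frac{1+3s}2$. The core of our proof is an oscillatory version of this bound (Proposition \ref{prop-key}). The lines are wave packets, and the number of points on a line is replaced by the number of times that the $L^2$ mass of a packet is used by a level set of $Eg$. Solving $\alpha=\frac{1+3s}2$ for $s$ is what produces the exponent $\frac{1+\alpha}6$.

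The difficulty is that wave packets have width $R^{1/2}$, and below this scale there is interference. We record the wave packets of all scales in one configuration, and show that the amount of interference is limited by the same incidence estimates that limit the overlap of the longest packets.

Several ideas come from earlier work. Furstenberg estimates were combined with decoupling by Demeter and Wang \cite{DW24}, Wang and Wu \cite{WW24}, and, for the present problem, Wu \cite{Wu25}. Our Lemma \ref{lem-decoupling} is a version of refined decoupling \cite{BD15,GIOW20}, with a proof in the spirit of \cite{GMW24}. Lemma \ref{lem-terminal} plays the role of the two-ends argument in \cite{WW24}. The decomposition of branching functions follows \cite{OS23}, and the last step is a broad-narrow argument as in \cite{BG11}. The only deep result that we use as an input is the theorem of Ren and Wang.

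\subsection*{Organization.}
In Section \ref{sec-packets} we turn a failure of Theorem \ref{thm-restriction} into inequalities between Lipschitz functions. In Section \ref{sec-incidence} we derive incidence estimates for these functions, and in Section \ref{sec-restriction} we reach a contradiction. In Section \ref{sec-means} we prove Theorem \ref{thm-means} and all claims of sharpness.

\subsection*{Notation.}
By $A\lesssim B$ we mean $A\leq CB$, where $C$ may depend on the curve and on fixed exponents. By $A\sim B$ we mean $A\lesssim B\lesssim A$. Dyadic intervals are half-open.

\section{From wave packets to counting functions}\label{sec-packets}

Since $\kappa=0$ for $q\geq4$ and the case $q=\infty$ is trivial, by interpolation we may assume $2\leq q\leq6$. After a shear and a translation we may assume $\phi'(0)=0$ and work on $[0,R)^2$.

Suppose the estimate in Theorem \ref{thm-restriction} fails. Normalize $\|g\|_q=1$. The parts of $g$ where $|g|\leq R^{-10}$ or $|g|\geq R^{10}$ have $L^1$ norm at most $R^{-10}$ and are negligible, and the rest splits into $O(\log R)$ dyadic levels. So there are $\eta>0$ and arbitrarily large $R$ for which
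\begin{equation}\label{failure}
\int_{[0,R)^2}|Eg|^q\,d\nu\geq R^{q\kappa+2\eta}\|g\|_2^2
\end{equation}
holds with some $\nu$ satisfying \eqref{ball} and some $g\neq0$ with $\frac12\leq|g|\leq1$ on $\{g\neq0\}$. Write $\|g\|_2^2=R^{-w}$. As $|Eg|\leq2\|g\|_2^2$, we have $0\leq w\leq10$.

For each integer $N\geq1$ we take one such example. After enlarging $R$ by a factor at most $4^N$, and replacing $2\eta$ by $\eta$ in \eqref{failure}, we may assume $K:=R^{1/(2N)}$ is a power of $2$. Write $A\lessapprox B$ for $A\leq(\log R)^{C_N}B$, and $A\approx B$ for $A\lessapprox B\lessapprox A$. The constants $C_N$ below do not depend on $R$, so we can take $R=R_N$ so large that $(\log R)^{C_N}=R^{o(1)}$ as $N\to\infty$.

\subsection{Cells}
A \emph{type} is a triple $P=(a,b,\lambda)$ with
$$0\leq a\leq\tfrac12,\quad0\leq b\leq1,\quad0\leq\lambda\leq\min\{1,a+b\}.$$
For a dyadic interval $\tau\subset[0,1)$ with left endpoint $\xi_\tau$, let $v_\tau:=-\phi'(\xi_\tau)$. If the entries of $P$ lie in $\frac1{2N}\Z$, a \emph{cell} of type $P$ is a set
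$$\{z\in\R^2:z_1-v_\tau z_2\in I,\ z_2\in I'\}\times\tau,$$
where $\tau,I,I'$ are dyadic intervals of lengths $R^{-a},R^b,R^\lambda$. We call $\tau$ its \emph{arc} and $I'$ its \emph{time interval}. When we speak of the center of a cell, or of distances, we refer to the parallelogram in $\R^2$. The cells of one type partition $\R^2\times[0,1)$.

We say $P$ is \emph{finer} than $P'=(a',b',\lambda')$ if $a\geq a'$, $b\leq b'$, $\lambda\leq\lambda'$. For any two types,
$$P\vee P':=(\max\{a,a'\},\min\{b,b'\},\min\{\lambda,\lambda'\})$$
is again a type. Notice that changing $v_\tau$ by $O(R^{-a})$ changes $z_1-v_\tau z_2$ by a constant plus $O(R^b)$ on a time interval of length $R^\lambda$. This gives the following two facts.
\begin{itemize}
\item If $P$ is finer than $P'$, a cell of type $P$ is covered by $O(1)$ adjacent cells of type $P'$, and a cell of type $P'$ meets $O(R^{|P-P'|_1})$ cells of type $P$.
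\item The intersection of a cell of type $P$ and a cell of type $P'$ meets $O(1)$ cells of type $P\vee P'$.
\end{itemize}

Let $c_j:=\frac j{2N}$. A \emph{packet of level $j$} is a cell of type $(c_j,c_j,2c_j)$. For $j<N$, a \emph{slab of level $j$} is a cell of type $(c_j,c_{j+1},2c_j)$. It is a union of $K$ packets of level $j$.

\subsection{Local constancy and orthogonality}
For a dyadic interval $\tau$ put $f_\tau:=E(g1_\tau)$ and
$$|z|_\tau:=|\tau|\,|z_1-v_\tau z_2|+|\tau|^2|z_2|,$$
$$W_\tau(z):=|\tau|^3(1+|z|_\tau)^{-10},\qquad A_\tau:=|f_\tau|^2*W_\tau.$$
Clearly $A_\tau\lesssim1$, and for every function $u$,
\begin{equation}\label{constant}
|u|^2*W_\tau(z+y)\leq(1+|y|_\tau)^{10}\,|u|^2*W_\tau(z).
\end{equation}
The Fourier support of $f_\tau$ lies in a translate of a bounded dilate of the polar set of $\{|z|_\tau\leq1\}$. Hence $|f_\tau|\lesssim|f_\tau|*W_\tau$, and $|f_\tau|^2\lesssim A_\tau$ by Cauchy-Schwarz.

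If $\tau'\subset\tau$ and $|\tau'|=|\tau|/K$, then $|y|_{\tau'}\lesssim|y|_\tau/K$, and so $W_\tau(y)\lesssim|\tau'|^3|y|_{\tau'}^{-10}$. It follows that $W_\tau*W_{\tau'}(z)\lesssim W_{\tau'}(z)$. Indeed, this is trivial if $|z|_{\tau'}\leq1$, and otherwise we split $\int W_\tau(y)W_{\tau'}(z-y)\,dy$ according to whether $|y|_{\tau'}\leq|z|_{\tau'}/2$. Therefore
\begin{equation}\label{two-scales}
|f_{\tau'}|^2*W_\tau\lesssim A_{\tau'}.
\end{equation}

For a packet $T$ with arc $\tau$ and center $z_T$, write $\|u\|_T^2:=|u|^2*W_\tau(z_T)$. By \eqref{constant} and Plancherel in $z_1$,
\begin{equation}\label{mass}
\sum_T|\tau|^{-1}\|f_\tau\|_T^2\lesssim\|g1_\tau\|_2^2,
\end{equation}
where $T$ ranges over the packets with arc $\tau$ and a given time interval.

For a slab $B$ with arc $\tau$ and center $z_B$, and for $\Lambda\in2^\Z$, let $\Theta(B,\Lambda)$ be the set of dyadic $\tau'\subset\tau$ of length $|\tau|/K$ with $\Lambda\leq A_{\tau'}(z_B)<2\Lambda$.

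\begin{lem}\label{lem-step}
Let $\Theta=\Theta(B,\Lambda)$ and $f_\Theta:=\sum_{\tau'\in\Theta}f_{\tau'}$. Then
$$\max_{T\subset B}\|f_\Theta\|_T^2\lesssim(\#\Theta)^2\Lambda,\qquad\sum_{T\subset B}\|f_\Theta\|_T^2\lesssim K\cdot\#\Theta\cdot\Lambda.$$
\end{lem}

\begin{proof}
The first estimate follows from the triangle inequality, \eqref{two-scales} and \eqref{constant}, as $|z_T-z_B|_{\tau'}\lesssim1$. For the second, take a Schwartz function $\psi$ on $\R$ with compact Fourier support and $|\psi|\geq1$ on $[-1,1]$. By \eqref{constant} the sum is
$$\lesssim|\tau|\int|f_\Theta|^2*W_\tau(z_B+(y,0))\,|\psi(y|\tau|/K)|^2\,dy.$$
For each $z$, the functions $y\mapsto f_{\tau'}(z+(y,0))\psi(y|\tau|/K)$ have boundedly overlapping Fourier supports. So $|f_\Theta|^2$ can be replaced by $\sum_{\tau'\in\Theta}|f_{\tau'}|^2$, and we conclude by \eqref{two-scales} and \eqref{constant}.
\end{proof}

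\subsection{A configuration of packets at all scales}
The packets of level $0$ are the unit squares $Q$, and $\sup_Q|Eg|\lesssim\|Eg\|_Q$. Those with $\|Eg\|_Q^2\leq R^{-20}$ or $\nu(Q)\leq R^{-20}$ are negligible in \eqref{failure}. By pigeonholing we find $\Lambda_0$, $k$, and a family of unit squares with $\|Eg\|_Q^2\sim\Lambda_0$ and $\nu(Q)\sim R^{-k}$, whose set $Y\subset\Z^2\cap[0,R)^2$ of lower left corners satisfies
\begin{equation}\label{level}
\Lambda_0^{q/2}R^{-k}\,\#Y\gtrapprox R^{q\kappa+\eta-w}.
\end{equation}

Let $T$ be a packet of level $j<N$ with arc $\tau$ and $\|f_\tau\|_T^2\geq R^{-30}$, and let $B$ be the slab containing it. By the first estimate in Lemma \ref{lem-step}, the classes $\Theta(B,\Lambda)$ with $\Lambda$ below a small multiple of $K^{-2}\|f_\tau\|_T^2$ contribute at most $\frac12\|f_\tau\|_T$ in total. Only $O(\log R)$ classes remain. So we can choose $\Lambda(T)\gtrsim K^{-2}\|f_\tau\|_T^2$ such that $\Theta(T):=\Theta(B,\Lambda(T))$ satisfies
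\begin{equation}\label{dominant}
\|f_{\Theta(T)}\|_T\gtrapprox\|f_\tau\|_T.
\end{equation}

Now pick $z\in Y$ uniformly at random and let $\tau_0=[0,1)$. Given $\tau_j$, let $T_j$ be the packet with arc $\tau_j$ over $z$, and pick $\tau_{j+1}\in\Theta(T_j)$ uniformly at random. By \eqref{constant}, $\|f_{\tau_{j+1}}\|^2_{T_{j+1}}\sim\Lambda(T_j)$. In particular these numbers stay above $R^{-30}$ and the process runs until $j=N$.

By pigeonholing there are numbers $\Lambda_{j+1}$, $n_j$ such that, with probability $\gtrapprox1$,
$$\Lambda(T_j)=\Lambda_{j+1},\quad n_j\leq\#\Theta(T_j)<2n_j,\quad\forall\,j<N.$$
Let $X$ be the set of outcomes $(z,\xi_{\tau_N})$ in this event. Each has probability at most $(\#Y\prod_jn_j)^{-1}$, so
\begin{equation}\label{size-X}
\#X\gtrapprox\#Y\prod_jn_j.
\end{equation}

Call a cell \emph{occupied} if it meets $X$. After passing to a subset for which \eqref{size-X} still holds, we may assume that any two occupied cells of the same type contain the same number of points of $X$, up to $\approx$. To see this, let $C_N'$ be the number of types. Pigeonhole to get $X_1\subset X$ with $\#X_1\gtrapprox\#X$, such that every cell of type $P$ meeting $X_1$ has between $m_P$ and $2m_P$ points of $X$. Then repeatedly empty any cell with fewer than $m_P\#X_1/(2C_N'\#X)$ remaining points. At most half of $X_1$ is removed.

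Let $R^{F_N(P)}$ be the number of occupied cells of type $P$. By this uniformity, if $P$ is finer than $P'$, then
\begin{equation}\label{uniform}
\parbox{0.8\textwidth}{the points of $X$ in an occupied cell of type $P'$ lie in $\approx R^{F_N(P)-F_N(P')}$ cells of type $P$.}
\end{equation}

Notice $R^{F_N(c_j,0,0)}$ is the number of pairs $(z,\tau_j)$ that occur. It is at most $\#Y$ for $j=0$, grows by a factor at most $2n_j$ at step $j$, and ends at $\#X$. So by \eqref{size-X},
\begin{equation}\label{branching}
R^{F_N(0,0,0)}\approx\#Y,\qquad R^{F_N(c_{j+1},0,0)-F_N(c_j,0,0)}\approx n_j.
\end{equation}

Define $M_N$ by $R^{M_N(0)}=\Lambda_0$ and $R^{M_N(c_j)-M_N(c_{j+1})}=\max\{1,\Lambda_j/\Lambda_{j+1}\}$. Then $R^{M_N(c_j)}\leq\Lambda_j$. All occupied packets in a slab $B$ of level $j$ have the same class $\Theta(B,\Lambda_{j+1})$. Hence \eqref{dominant} and Lemma \ref{lem-step} give
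\begin{align}
R^{M_N(c_j)-M_N(c_{j+1})}&\lessapprox n_j^2,\label{coherent}\\
R^{F_N(c_j,c_j,2c_j)-F_N(c_j,c_{j+1},2c_j)}&\lessapprox Kn_j\,R^{M_N(c_{j+1})-M_N(c_j)}.\label{orthogonal}
\end{align}
Both are trivial when $\Lambda_j\leq\Lambda_{j+1}$.

\subsection{Passing to the limit}
Up to errors $o(1)$, the functions $F_N$ and $M_N$ are bounded and Lipschitz, uniformly in $N$. Along a subsequence they converge uniformly to Lipschitz functions $F$, defined on all types, and $M$, defined on $[0,\frac12]$. We may assume $k$ and $w$ converge too, and we keep these letters for the limits. From now on, cells with real parameters mean cells for large $N$, with $a,b$ rounded up to $\frac1{2N}\Z$ and $\lambda$ rounded down.

Let $\Delta:=\{(a,b):0\leq a\leq b,\ a+b\leq1\}$ and $F(a,b):=F(a,b,a+b)$. Define
\begin{align*}
D(c)&:=F(c,0,0)-F(0,0),\\
\Sigma(2c)&:=M(c)+c+F(c,c),\\
\rho(a,b)&:=\Sigma(a+b)-F(a,b)-b,\qquad(a,b)\in\Delta.
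\end{align*}
On a logarithmic scale, $D(c)$ counts the arcs of length $R^{-c}$ at a point, $\Sigma(\lambda)$ is the total $L^2$ mass of the occupied packets of length $R^\lambda$, and $\rho(a,b)$ is the density of this mass in an $R^b\times R^{a+b}$ cell. Notice $\rho(c,c)=M(c)$.

\begin{prop}\label{prop-model}
If $P$ and $P'$ are both finer than $P_0$, then
\begin{equation}\label{submodular}
0\leq F(P\vee P')-F(P')\leq F(P)-F(P_0)\leq|P-P_0|_1.
\end{equation}
Moreover, for $0\leq c\leq c'\leq\frac12$, $(a,b)\in\Delta$ and $0\leq\lambda\leq a+b$,
\begin{gather}
M(c)-M(c')\leq2\,(D(c')-D(c)),\label{P-coherent}\\
\Sigma(\lambda)-\Sigma(a+b)\leq F(a,b,\lambda)-F(a,b),\label{P-shading}\\
\Sigma(1)\leq-w,\qquad\rho(a,b)\leq-a-b,\label{P-mass}\\
F(a,0,0)-F(a,b)\leq k+\beta a+\alpha b,\label{P-ball}\\
\tfrac q2M(0)+F(0,0)-k+w\geq q\kappa+\eta.\label{P-failure}
\end{gather}
\end{prop}

\begin{proof}
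The two facts about cells and \eqref{uniform} give \eqref{submodular}. By \eqref{branching}, the estimates \eqref{coherent} and \eqref{level} become \eqref{P-coherent} and \eqref{P-failure}.

An $R^b\times R^{a+b}$ parallelogram is covered by $O(R^a)$ balls of radius $R^b$, and also by $O(1)$ balls of radius $R^{a+b}$. By \eqref{ball} it contains $O(R^{k+\beta a+\alpha b})$ points of $Y$, which is \eqref{P-ball}.

An occupied packet of level $j$ contributes $\gtrsim R^{M_N(c_j)+c_j}$ to \eqref{mass}. Summing over all occupied packets of level $N$ gives $\Sigma(1)\leq-w$. Next let $2c=a+b$, and sum over the occupied packets of type $(c,c,2c)$ that meet a given occupied cell of type $(a,b,2c)$. They have the same time interval, and their arcs lie in an interval of length $R^{-a}$. As $|g|\leq1$, we get $M(c)+c+F(c,c)-F(a,b)\leq-a$. This proves \eqref{P-mass}.

It remains to prove \eqref{P-shading}. Let $c=c_j$, $c'=c_{j+1}$ and $\lambda\leq2c$. For finite $N$, \eqref{submodular} holds up to factors $\approx1$. So, up to such factors,
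\begin{align*}
F_N(c',c,\lambda)-F_N(c,c,\lambda)&\geq F_N(c',0,0)-F_N(c,0,0),\\
F_N(c',c,\lambda)-F_N(c',c',\lambda)&\leq F_N(c,c,2c)-F_N(c,c',2c).
\end{align*}
Subtract, and insert \eqref{branching} and \eqref{orthogonal}. The factor $n_j$ cancels. Summing in $j$ and letting $N\to\infty$, we see that
$$c\mapsto M(c)+c+F(c,c,\lambda)$$
is nondecreasing on $[\frac\lambda2,\frac12]$. With $2c=a+b$ this gives
$$\Sigma(\lambda)-\Sigma(2c)\leq F(c,c,\lambda)-F(c,c).$$
The right hand side is at most $F(a,b,\lambda)-F(a,b)$ by \eqref{submodular}, because $a\leq c\leq b$.
\end{proof}

By \eqref{P-shading} and \eqref{submodular}, $\Sigma'\geq-1$ almost everywhere.

\section{From Furstenberg sets to incidence estimates}\label{sec-incidence}

A finite $\delta$-separated set $Z$ is a $(\delta,s,C)$-set if $\#(Z\cap B(x,r))\leq Cr^s\#Z$ for all $x$ and all $r\geq\delta$. We identify a square with its center, and a line with its slope and intercept. The following is Theorem 4.1 in \cite{RW23} after point-line duality. The constant $C$ is harmless by pigeonholing and rescaling, and the case $t=0$ is trivial.

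\begin{thm}[Ren-Wang]\label{thm-RW}
Given $s\in(0,1]$, $t\in[0,2]$ and $\epsilon>0$, there is $\epsilon'>0$ such that the following holds for every $C$ and all small enough $\delta$. Suppose $\mathcal L$ is a nonempty $(\delta,t,\delta^{-\epsilon'})$-set of lines with slopes and intercepts in $[-C,C]$. Suppose that for each line we are given a $(\delta,s,\delta^{-\epsilon'})$-set of $H$ dyadic $\delta$-squares in $[-C,C]^2$, within distance $C\delta$ of it. Then the number of distinct squares is at least
$$H\,\delta^{-\min\{t,\frac{s+t}2,1\}+\epsilon}.$$
\end{thm}

For $0\leq a\leq a'\leq\frac12$ and $a'+b\leq1$ define
\begin{align*}
d_b(a,a')&:=F(a',b,a+b)-F(a,b),\\
r_b(a,a')&:=F(a',b,a+b)-F(a',b).
\end{align*}
Consider the short cells of type $(a,b,a+b)$ and the long cells of type $(a',b,a'+b)$. Then $d_b$ counts the long cells through a short one, and $r_b$ counts the short cells along a long one. If $(a',b)\in\Delta$, then \eqref{P-shading} reads
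\begin{equation}\label{r-bound}
r_b(a,a')\geq\Sigma(a+b)-\Sigma(a'+b),
\end{equation}
or equivalently
\begin{equation}\label{horizontal}
\rho(a,b)\leq\rho(a',b)+d_b(a,a').
\end{equation}

By \eqref{submodular}, $d_b(a,a')$ is nondecreasing in $b$, it lies between $D(a')-D(a)$ and $a'-a$, and $d_b(a,a'')\leq d_b(a,a')+d_b(a',a'')$. Let
$$D_b(a,a'):=\sup\sum_id_b(a_i,a_{i+1}),$$
where the supremum is over all finite partitions of $[a,a']$. The sums increase under refinement, so $D_b$ is additive over adjacent intervals. It is nondecreasing in $b$, and
\begin{equation}\label{D-bounds}
D(a')-D(a)\leq d_b(a,a')\leq D_b(a,a')\leq a'-a.
\end{equation}

We say $\Sigma$ is \emph{$s$-steep} on $[\lambda_0,\lambda]$, where $s>0$ and $\lambda_0<\lambda$, if
$$\Sigma(\lambda')-\Sigma(\lambda)\geq s(\lambda-\lambda'),\quad\forall\,\lambda'\in[\lambda_0,\lambda].$$
This forces $s\leq1$. In the rest of this section we assume
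\begin{equation}\label{standing}
0\leq x_0<x_1\leq\tfrac\lambda2\leq\tfrac12,\qquad\Sigma\text{ is $s$-steep on }[\lambda-(x_1-x_0),\lambda].
\end{equation}
For $0\leq x\leq\frac\lambda2$ we write
$$\ell(x):=F(x,\lambda-x),\qquad h(x):=\rho(x,\lambda-x)=\Sigma(\lambda)-\lambda+x-\ell(x).$$
The function $\ell$ is nondecreasing and $2$-Lipschitz.

The geometry behind \eqref{standing} is the following. Let $b=\lambda-x_1$ and $\delta=R^{-(x_1-x_0)}$. Call the occupied cells of types
$$(x_0,\lambda-x_0,\lambda),\qquad(x_1,b,\lambda),\qquad(x_0,b,x_0+b)$$
\emph{boxes}, \emph{tubes} and \emph{squares} respectively. Fix a box and map it affinely to the unit square. The squares with the same arc become dyadic $\delta$-squares. Since $\phi'$ is bi-Lipschitz, the tubes that meet the box become $\delta$-neighborhoods of $\gtrsim\delta$-separated lines, with bounded slopes and intercepts.

\begin{lem}\label{lem-RW}
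Assume \eqref{standing}, and suppose $\ell(x)-\ell(x_0)\geq t(x-x_0)$ on $[x_0,x_1]$ for some $t\geq0$. Then for all $b\leq\lambda-x_1$,
$$D_b(x_0,x_1)\leq\ell(x_1)-\ell(x_0)-\min\left\{t,\tfrac{s+t}2,1\right\}(x_1-x_0).$$
\end{lem}

\begin{proof}
We may take $b=\lambda-x_1$. Fix a partition $x_0=a_0<\dots<a_J=x_1$ of small mesh $\zeta$ and write $r_i:=r_b(a_i,a_{i+1})$. By telescoping,
\begin{equation}\label{telescope}
\sum_id_b(a_i,a_{i+1})=\ell(x_1)-F(x_0,b)+\sum_ir_i.
\end{equation}

Fix a box. By \eqref{uniform} it shares points of $X$ with $R^{\ell(x_1)-\ell(x_0)+o(1)}$ tubes. Those whose lines lie in a ball of radius $R^{-(x-x_0)}$ are covered by $O(1)$ cells of type $(x,\lambda-x,\lambda)$, so their number is at most $R^{\ell(x_1)-\ell(x)+o(1)}$. Hence the lines form a $(\delta,t,R^{o(1)})$-set.

Next we choose squares. By \eqref{uniform}, each occupied cell of type $(a_{i+1},b,a_{i+1}+b)$ meets $R^{r_i+o(1)}$ occupied cells of type $(a_i,b,a_i+b)$ with distinct time intervals. Choose the same number of them for every such cell, and call them its children. Starting from a tube and passing to children $J$ times, we obtain $H=R^{\sum r_i+o(1)}$ squares with distinct time intervals, all within $O_J(\delta)$ of its line. The proportion of them in one dyadic time interval of length $R^{a_j+b}$ is at most
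$$R^{-\sum_{i\geq j}r_i+o(1)}\leq R^{\Sigma(\lambda)-\Sigma(a_j+b)+o(1)}\leq R^{-s(x_1-a_j)+o(1)},$$
by \eqref{r-bound} and steepness. So they form a $(\delta,s,R^{\zeta+o(1)})$-set.

All the chosen squares lie in $O_J(1)$ boxes, so there are at most $R^{F(x_0,b)-\ell(x_0)+o(1)}$ of them. Given $\epsilon>0$, if $\zeta$ is small enough then Theorem \ref{thm-RW} yields
$$F(x_0,b)-\ell(x_0)\geq\sum_ir_i+\left(\min\left\{t,\tfrac{s+t}2,1\right\}-\epsilon\right)(x_1-x_0).$$
Insert this into \eqref{telescope}. Since refining the partition only increases the left hand side of \eqref{telescope}, the lemma follows.
\end{proof}

Now we remove the assumption on $\ell$. Put $\gamma:=1-s$ and
$$U(x_0,x_1):=\max_{[x_0,x_1]}\,(h(x)-\gamma x),\qquad V(x_0,x_1):=\max_{[x_0,x_1]}\,(h(x)+\gamma x).$$

\begin{lem}\label{lem-profile}
Assume \eqref{standing}. Then for all $b\leq\lambda-x_1$,
$$D_b(x_0,x_1)\leq\tfrac12U(x_0,x_1)+\tfrac12V(x_0,x_1)-h(x_1).$$
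\end{lem}

Notice the conclusion also holds when $x_0=x_1$, as both sides vanish.

\begin{proof}
Take $0=t_0<\dots<t_J=2-s$ with steps at most $\epsilon$, such that one of the $t_i$ equals $s$. Let $u_0=x_0$, let $u_i$ minimize $\ell(u)-t_iu$ on $[u_{i-1},x_1]$ for $1\leq i\leq J$, and let $u_{J+1}=x_1$. Then Lemma \ref{lem-RW} applies on each nontrivial interval $[u_i,u_{i+1}]$ with $t=t_i$. Also
$$\ell(u_{i+1})-\ell(u_i)\leq(t_i+\epsilon)(u_{i+1}-u_i),\quad i<J.$$
Let $x$ be the $u_i$ with $t_i=s$, and let $y=u_J$. Adding up, we obtain
\begin{align*}
D_b(x_0,x)&\leq\epsilon,\\
D_b(x,y)&\leq\tfrac12\big(\ell(y)-\ell(x)-s(y-x)\big)+\epsilon,\\
D_b(y,x_1)&\leq\ell(x_1)-\ell(y)-(x_1-y).
\end{align*}
The sum of the right hand sides is $\frac12(h(x)-\gamma x)+\frac12(h(y)+\gamma y)-h(x_1)+2\epsilon$.
\end{proof}

The last lemma of this section says that transversality alone forces the tubes to spread out.

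\begin{lem}\label{lem-broad}
Assume \eqref{standing}, and suppose $D(x)>D(x_0)$ for all $x>x_0$. Then $U(x_0,x_1)=h(x_0)-\gamma x_0$.
\end{lem}

\begin{proof}
We need $\ell(x)-\ell(x_0)\geq s(x-x_0)$ on $[x_0,x_1]$. As \eqref{standing} is preserved when $x_1$ decreases, it suffices to consider $x=x_1$.

Fix a tube $T$ and a small $\epsilon>0$. By \eqref{r-bound} and steepness, $T$ meets at least $R^{s(x_1-x_0)-o(1)}$ squares with distinct time intervals. By \eqref{D-bounds} we have $d_b(x_0,x_0+\epsilon)>0$, where $b=\lambda-x_1$. So by \eqref{uniform}, for large $N$ each of these squares meets a tube $T'$ whose arc is at distance at least $R^{-x_0-\epsilon-o(1)}$ from the arc of $T$. Such a tube stays within $O(R^b)$ of $T$ for a time at most $R^{b+x_0+\epsilon+o(1)}$, so it arises from at most $R^{\epsilon+o(1)}$ of our squares. All the tubes $T'$ are covered by $O(1)$ boxes. Hence $\ell(x_1)-\ell(x_0)\geq s(x_1-x_0)-\epsilon$.
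\end{proof}

\section{From incidence estimates to weighted restriction}\label{sec-restriction}

\subsection{A bound on interference}
The factor $2$ in \eqref{P-coherent} corresponds to packets that add up with no cancellation. We first show that this is impossible where $\Sigma$ decreases quickly.

\begin{lem}\label{lem-decoupling}
For $0\leq y\leq m\leq\frac12$,
$$M(y)-M(m)\leq D_m(y,m)+(m-y)-\tfrac12\big(\Sigma(2y)-\Sigma(2m)\big).$$
\end{lem}

\begin{proof}
Let $G(c):=D_m(0,c)$. All functions involved are Lipschitz, so it suffices to show that for almost every $c\in(0,m)$,
\begin{equation}\label{derivative}
-M'(c)\leq G'(c)+1+\Sigma'(2c).
\end{equation}
By \eqref{P-coherent} and \eqref{D-bounds}, $-M'\leq2D'\leq G'+D'$. This settles the points where $D'(c)\leq1+\Sigma'(2c)$.

Recall $D'\leq1$ and $-\Sigma'\leq1$. So almost all other points are covered by countably many sets of the form
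$$Z=\{c:D(c+u)-D(c)\geq s'u,\ \Sigma(2c-u)-\Sigma(2c)\geq su,\ \forall\,u\in[0,u_0]\},$$
where $s,s',u_0>0$ and $s+s'>1$. Let $c\in Z\cap(0,m)$ be a density point of $Z$ at which $M$ and $G$ are differentiable. We shall show $-M'(c)\leq G'(c)$, which implies \eqref{derivative}.

Fix an integer $J$. Since $c$ is a density point, there are arbitrarily small $\epsilon\in(0,u_0)$ such that $y_j:=c+j\epsilon$ lies in $Z\cap(0,m)$ for all $0\leq j\leq J+1$. For $j<J$ we use the notation of Section \ref{sec-incidence} with $\lambda=2y_{j+1}$, and let
$$t:=\inf_{0<u\leq\epsilon}\frac{\ell(y_j+u)-\ell(y_j)}u.$$
By \eqref{D-bounds} and Lemma \ref{lem-RW}, for $0<u\leq\epsilon$,
$$s'u\leq D_{y_{j+1}}(y_j,y_j+u)\leq\ell(y_j+u)-\ell(y_j)-\min\left\{t,\tfrac{s+t}2,1\right\}u.$$
Hence $t\geq s'+\min\{t,\frac{s+t}2,1\}$. The minimum cannot be $t$. It cannot be $\frac{s+t}2$ either, for then $\frac{s+t}2\geq s+s'>1$. So it is $1$, and the case $u=\epsilon$ gives
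$$d_{y_{j+1}}(y_j,y_{j+1})\leq\ell(y_{j+1})-\ell(y_j)-\epsilon=\rho(y_j,y_{j+2})-\rho(y_{j+1},y_{j+1}).$$
Together with two applications of \eqref{horizontal}, this shows
$$\rho(y_j,y_{j+1})\leq\rho(y_j,y_{j+2})\leq\rho(y_{j+1},y_{j+2})+D_m(y_j,y_{j+1}).$$
Sum over $j<J$. Since $\rho$ is Lipschitz and equals $M$ on the diagonal,
$$M(c)-M(c+J\epsilon)\leq G(c+J\epsilon)-G(c)+C\epsilon,$$
with $C$ independent of $J$. Divide by $J\epsilon$, let $\epsilon\to0$, and then let $J\to\infty$.
\end{proof}

\subsection{An oscillatory Furstenberg estimate}

\begin{prop}\label{prop-key}
Suppose $(a,b)\in\Delta$, $\lambda=a+b+L\leq1$ with $L>0$, and $\Sigma$ is $s$-steep on $[a+b,\lambda]$.
\begin{enumerate}[(1)]
\item There exists $x\in[a,\frac\lambda2]$ such that
$$\rho(a,b)\leq\rho(x,\lambda-x)+\frac{1-s}2L.$$
\item If $a=b$ and $D(c)>D(a)$ for all $c>a$, then one can take $x=a$.
\end{enumerate}
\end{prop}

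\begin{proof}
We keep the notation $h,\gamma,U,V$. Let $m:=\frac\lambda2$ and $h^*:=\max_{[a,m]}h$.

If $b\geq m$, put $x_1=\lambda-b=a+L$. By \eqref{horizontal} and Lemma \ref{lem-profile},
$$\rho(a,b)\leq h(x_1)+D_b(a,x_1)\leq\tfrac12(h^*-\gamma a)+\tfrac12(h^*+\gamma x_1)=h^*+\tfrac\gamma2L.$$

Now suppose $b<m$, which is always the case in (2). Then $m-a\leq L$, so \eqref{standing} holds for all subintervals of $[a,m]$. For any $y\in[b,m]$, by \eqref{horizontal}, \eqref{P-coherent} and Lemma \ref{lem-decoupling} respectively,
\begin{align*}
\rho(a,b)&\leq M(b)+D_m(a,b),\\
M(b)&\leq M(y)+2D_m(b,y),\\
M(y)&\leq h(m)+D_m(y,m)+\gamma(m-y).
\end{align*}
In the last line we used steepness and $M(m)=h(m)$. Add these up and apply Lemma \ref{lem-profile} to $D_m(a,m)$:
\begin{equation}\label{any-y}
\rho(a,b)\leq\tfrac12U(a,m)+\tfrac12V(a,m)+D_m(b,y)+\gamma(m-y).
\end{equation}

Suppose first that the maximum $V(a,m)$ is attained at some $y\in[b,m]$. For this $y$, Lemma \ref{lem-profile} gives
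$$D_m(b,y)\leq\tfrac12U(b,m)-\tfrac12V(a,m)+\gamma y,$$
and \eqref{any-y} becomes
\begin{equation}\label{good-y}
\rho(a,b)\leq\tfrac12U(a,m)+\tfrac12U(b,m)+\gamma m.
\end{equation}
The right hand side is at most $h^*+\gamma(m-\frac{a+b}2)=h^*+\frac\gamma2L$. Otherwise $V(a,m)\leq h^*+\gamma b$, and \eqref{any-y} with $y=b$ gives the same bound. This proves (1).

If $a=b$ we are in the first case. Under the assumption of (2), \eqref{good-y} and Lemma \ref{lem-broad} give $\rho(a,a)\leq h(a)+\gamma(m-a)=h(a)+\frac\gamma2L$.
\end{proof}

Next we use the first part to pass to longer and longer cells, until the $L^2$ mass of $g$ is used only once.

\begin{lem}\label{lem-terminal}
For every $c\in[0,\frac12]$ there exists $\lambda\in[2c,1]$ such that $\Sigma(\lambda)\leq-w$ and
$$\Sigma(2c)+2c+2M(c)\leq-w-\lambda.$$
\end{lem}

\begin{proof}
Let $\Psi(a,b):=\Sigma(a+b)+(a+b)+2\rho(a,b)$, so the left hand side is $\Psi(c,c)$. Given $\epsilon>0$, let $(a,b)$ maximize $\Psi(a,b)+\epsilon(a+b)$ on $\Delta\cap\{a+b\geq2c\}$, and put $\lambda=a+b$.

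We claim $\Sigma(\lambda)\leq\Sigma(1)$. If not, then
$$\bar s:=\sup_{\lambda<\lambda'\leq1}\frac{\Sigma(\lambda)-\Sigma(\lambda')}{\lambda'-\lambda}>0.$$
Take $s>0$ with $\bar s-\epsilon<s<\bar s$, and let $\lambda_1$ minimize $\Sigma(\lambda')+s\lambda'$ on $[\lambda,1]$. Then $L:=\lambda_1-\lambda>0$, and $\Sigma$ is $s$-steep on $[\lambda,\lambda_1]$. By Proposition \ref{prop-key}(1) there is $x$ with
$$\Psi(a,b)-\Psi(x,\lambda_1-x)\leq\bar sL-L+(1-s)L<\epsilon L,$$
which contradicts maximality.

By the claim and \eqref{P-mass}, we have $\Sigma(\lambda)\leq-w$ and $\Psi(c,c)-\epsilon\leq\Psi(a,b)\leq-w-\lambda$. Take a limit point of $\lambda$ as $\epsilon\to0$.
\end{proof}

\subsection{Proof of the estimate in Theorem \ref{thm-restriction}}
Let $a:=\max\{c\in[0,\frac12]:D(c)=0\}$. Then $F(a,0,0)=F(0,0)$, and $M(0)\leq M(a)$ by \eqref{P-coherent}. Denote
$$s_0:=\frac{2\alpha-1}3,\qquad k':=k+(\alpha+\beta)a-F(0,0)+F(a,a).$$
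Then \eqref{P-ball} says
\begin{equation}\label{ball-rescaled}
F(a,a)-F(a,a+L)\leq k'+\alpha L,\quad0\leq L\leq1-2a.
\end{equation}
In particular $k'\geq0$. We claim
\begin{equation}\label{reuse}
\Sigma(2a)-\Sigma(2a+L)\leq k'+s_0L,\quad0\leq L\leq1-2a.
\end{equation}

It suffices to prove this with $s_0$ replaced by an arbitrary $s>s_0$, and only for an $L$ that minimizes $\Sigma(2a+L)+sL$. If $L=0$ there is nothing to prove. Otherwise $\Sigma$ is $s$-steep on $[2a,2a+L]$, and Proposition \ref{prop-key}(2) gives $\rho(a,a)\leq\rho(a,a+L)+\frac{1-s}2L$. By the definition of $\rho$ and \eqref{ball-rescaled},
\begin{align*}
\Sigma(2a)-\Sigma(2a+L)&\leq F(a,a)-F(a,a+L)-\tfrac{1+s}2L\\
&\leq k'+\left(\alpha-\tfrac{1+s}2\right)L\leq k'+sL.
\end{align*}
This proves \eqref{reuse}.

Now let $\lambda=2a+L$ be given by Lemma \ref{lem-terminal} with $c=a$, and put $S:=\Sigma(2a)+w-k'$. By \eqref{reuse}, Lemma \ref{lem-terminal} and $k'\geq0$,
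$$S\leq s_0L,\qquad2M(a)\leq-S-4a-L.$$
By the definitions of $\Sigma$ and $k'$,
$$M(a)+F(0,0)-k+w=S+(\alpha+\beta-1)a.$$
Since $2\leq q\leq6$, it follows that
\begin{align*}
\tfrac q2M(0)+F(0,0)-k+w&\leq\tfrac{q-2}2M(a)+S+(\alpha+\beta-1)a\\
&\leq\tfrac{6-q}4S-\tfrac{q-2}4L+(\alpha+\beta+1-q)a\\
&\leq\left(\alpha-\tfrac{q(1+\alpha)}6\right)L+\tfrac{\alpha+\beta+1-q}2\cdot2a.
\end{align*}
As $L+2a\leq1$, the last expression is at most $q\kappa$. This contradicts \eqref{P-failure} and completes the proof.

\section{From weighted restriction to circular means}\label{sec-means}

\subsection{The lower bound in Theorem \ref{thm-means}}
After cutting $\Gamma$ into finitely many arcs and making affine changes of variables, we may assume $\Gamma$ is the graph of $\phi$. We begin with a decomposition from \cite{Wol99}. On the unit disc, the potential
$$\int\min\{R,|x-y|^{-1}\}^\alpha\,d\mu(y)$$
lies between $2^{-\alpha}\|\mu\|$ and $R^\alpha\|\mu\|$. Restricting $\mu$ to its dyadic level sets, we write $\mu$ as a sum of $O(\log(2R))$ measures $\mu_j$ with
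$$2^j\|\mu_j\|\lesssim I_\alpha(\mu),\qquad\mu_j(B(x,r))\lesssim2^jr^\alpha,\quad\forall\,r\geq R^{-1}.$$
In particular $\|\mu_j\|\lesssim2^j$. The image of $2^{-j}R^\alpha\mu_j$ under $x\mapsto Rx$ satisfies \eqref{ball} up to a constant. So with $q=p'\geq2$, by duality, H\"older's inequality and Theorem \ref{thm-restriction},
\begin{align*}
\|\hat\mu_j(R\,\cdot)\|_{L^p(\Gamma)}&\lesssim\sup_{\|g\|_q=1}\int|Eg(Rx)|\,d\mu_j(x)\\
&\lesssim_\epsilon\|\mu_j\|^{\frac1p}(2^jR^{-\alpha})^{\frac1q}R^{\kappa+\epsilon}\lesssim I_\alpha(\mu)^{\frac12}R^{\kappa-\frac\alpha q+\epsilon}.
\end{align*}
Since $K_p(\alpha)=\frac12-\frac{1+\beta-\alpha}{2q}$, this shows
$$\sigma_p(\alpha;\Gamma)\geq\min\left\{\frac\alpha q,\ K_p(\alpha),\ \frac{1+\alpha}6\right\}.$$
If $p\geq\frac3{1+\beta}$, then $\frac\alpha q\geq\frac{\alpha(2-\beta)}3\geq\frac{1+\alpha}6\geq K_p(\alpha)$, and the last inequality is an equality at $p=\frac3{1+\beta}$. For smaller $p$ we use that $\sigma_p$ is nonincreasing in $p$. This proves the first inequality in \eqref{two-sided}.

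\subsection{Knapp examples}
The examples below are of familiar kinds, and we claim no novelty for them. See \cite{Wol99,Wu25,CGL26} for examples in this problem, and \cite{Bou16} for the use of Gauss sums.

To prove $\sigma_p(\alpha;\Gamma)\leq\sigma$ it suffices to find, for arbitrarily large $R$, a function $g\neq0$ and a measure $\nu$ on $B(0,CR)$ with
\begin{equation}\label{test}
I_\alpha(\nu)\leq R^{\alpha+o(1)},\qquad\int|Eg|\,d\nu\geq R^{\alpha-\sigma-o(1)}\|g\|_{p'}.
\end{equation}
Indeed, after restricting $\nu$ to a set on which the argument of $Eg$ varies by at most $\frac\pi2$, the absolute value can be moved outside the integral. Then we test \eqref{def-sigma} on $R^{-\alpha}\nu$, rescaled to the unit disc.

Let $\frac{2\alpha}{\alpha+\beta+1}\leq\lambda\leq1$ and $r=R^\lambda$. We can choose $J\sim R^\alpha r^{-(\alpha+\beta)/2}$ disjoint intervals $\tau_j\subset[0,1]$ of length $r^{-1/2}$. Let $z_j$ be independent uniform random points of $B(0,R)$. Let $g_j$ be the modulation of $1_{\tau_j}$ for which $|Eg_j|\gtrsim r^{-1/2}$ on a rectangle of dimensions $\sim r^{1/2}\times r$ centered at $z_j$. Let $\nu_j$ be the uniform measure of mass $r^{(\alpha+\beta)/2}$ on this rectangle. A direct computation shows $\nu_j(B(z,u))\lesssim\min\{u^2,u^\alpha\}$ for all $u>0$. So for $\alpha<2$, the measure $\nu=\sum\nu_j$ satisfies
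$$\mathbb E\,I_\alpha(\nu)\lesssim\|\nu\|\log R+\|\nu\|^2R^{-\alpha}\lesssim R^\alpha\log R.$$
Fix points $z_j$ for which $I_\alpha(\nu)\lesssim R^\alpha\log R$. By Khintchine's inequality there are signs such that $g=\sum\pm g_j$ satisfies $\int|Eg|\,d\nu\gtrsim R^\alpha r^{-1/2}$, while $\|g\|_{p'}=(Jr^{-1/2})^{1/p'}$. Hence
$$\sigma_p(\alpha;\Gamma)\leq\frac\lambda2+\frac1{p'}\left(\alpha-\frac{\lambda(\alpha+\beta+1)}2\right).$$
The two endpoint values of $\lambda$ give the second inequality in \eqref{two-sided}.

A single pair $(g_j,\nu_j)$ with $r=R$ shows that the second term in $\kappa$ is necessary for every curve. For the first term, take $g=1$ and a point mass at the origin.

\subsection{The parabola}
Let $\phi(\xi)=\xi^2$. It remains to prove $\sigma_p(\alpha;\Gamma)\leq\frac{1+\alpha}6$ and that the third term in $\kappa$ is necessary. For $\alpha=\frac12$ and $\alpha=2$ this is covered by the last subsection, so let $\frac12<\alpha<2$. Let $R=N^2$ with $N$ a large integer, and $Q:=R^{(2\alpha-1)/6}$. Take $\chi\in C_0^\infty((0,1))$ equal to $1$ on $[\frac14,\frac34]$, and
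$$g(\xi):=\chi(\xi)\,N^{-1/2}\sum_{n=1}^Ne^{2\pi i(\sqrt2\,n^2-nN\xi)}.$$
By Weyl's inequality, $\|g\|_\infty\leq R^{o(1)}$.

On $\Omega:=[-4R,-3R]\times[4R,5R]$, the stationary point $\frac{nN-z_1}{2z_2}$ of the $n$th term of $Eg$ lies in $[\frac14,\frac34]$. So by stationary phase,
$$|Eg(z)|=(2Nz_2)^{-1/2}\left|\sum_{n=1}^Ne^{2\pi i(ny_1/N+n^2y_2/R)}\right|+O(N^{1/2}R^{-3/2}),$$
where
$$y=y(z):=\left(\frac{Rz_1}{2z_2},\ \sqrt2R-\frac{R^2}{4z_2}\right).$$
The map $z\mapsto y$ is bi-Lipschitz on $\Omega$ with absolute constants, and its image contains a square $\Omega'$ of side $\sim R$.

Let $Z$ be the set of points $(Nj/m,Rl/m)$ in the middle half of $\Omega'$, where $m\in[Q,2Q]$ is prime, $j,l\in\Z$ and $m\nmid l$. For $u\leq N$,
$$\sum_{n\leq u}e^{2\pi i(jn+ln^2)/m}=\frac um\,\mathcal G+O(m^{1/2}\log m),$$
where $\mathcal G$ is a Gauss sum of modulus $m^{1/2}$. Since $Q\log Q=o(N)$, partial summation shows that the sum in the formula for $|Eg|$ has modulus $\gtrsim NQ^{-1/2}$ whenever $y$ is within a small constant distance of $Z$. Let $\nu$ be the Lebesgue measure on the set of such $z$. On this set
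$$|Eg|\gtrsim(NQ)^{-1/2}=R^{-\frac{1+\alpha}6}.$$

The fractions $l/m$ are distinct, so $\|\nu\|\sim\#Z\sim NQ^3/\log Q\sim R^\alpha/\log R$. The rows of $Z$ are $\gtrsim R/Q^2$ apart, and the points in a row are $\gtrsim N/Q$ apart. Therefore, for $1\leq u\leq R$,
$$\nu(B(z,u))\lesssim\left(1+\frac{uQ^2}R\right)\left(1+\frac{uQ}N\right).$$
This is $\lesssim u^{1/2}$ if $u\leq R/Q^2$, and $\lesssim R^\alpha(u/R)^2$ otherwise. In both cases it is $\lesssim u^\alpha$. So $\nu$ satisfies \eqref{ball} up to a constant, and \eqref{test} holds with $\sigma=\frac{1+\alpha}6$ for every $p$. Also
$$\|Eg\|_{L^q(\nu)}\geq R^{\frac\alpha q-\frac{1+\alpha}6-o(1)}\|g\|_q.$$
This completes the proofs of Theorems \ref{thm-restriction} and \ref{thm-means}.

\end{document}
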